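\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The first moment is the threshold for universality of the least singular value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the smallest singular values of an $N\times N$ matrix with i.i.d.\ real entries. We prove that, once multiplied by the local density of states, they converge to the same law as for Gaussian matrices whenever the entries are non-constant and have a finite moment of some order $p>1$. No centering, symmetry, smoothness or regularity of the tail is assumed. The exponent $1$ is optimal: we construct a law with finite moments of all orders $p<1$ for which no normalization produces the Gaussian limit. Universality also holds for every law with tail $t^{-a+o(1)}$, $a>0$, and for matrices whose rows are i.i.d.\ copies of an arbitrary random vector plus a noise which may be almost $\sqrt N$ times shorter. The proof rests on a positivity inequality valid for all matrices with i.i.d.\ rows. It uses neither a limiting spectral distribution nor Dyson Brownian motion.
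\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{Introduction}

The least singular value of a square matrix is its distance from the singular matrices, and it governs the stability of the associated linear system. For random matrices it is therefore a basic quantity in the average case and smoothed analysis of algorithms, see \cite{SST}.

For Gaussian entries its limiting law was computed by Edelman \cite{Ed}. Tao and Vu \cite{TV} proved that the same law appears for all centered entries with a finite moment of sufficiently high order, and Che and Lopatto \cite{CL} extended this universality to sparse matrices. The order of magnitude is known under a second moment \cite{RV,RT,Ta}, and lower bounds are available for some heavier tails \cite{Li}.

Less is known about the limiting law when the variance is infinite. Louvaris \cite{Lo} proved that Edelman's law persists when each entry is a symmetric $a$-stable variable plus an independent symmetric variable of finite variance, for all $a\in(0,2)$ outside a countable set. His proof adapts the three step strategy of Aggarwal, Lopatto and Yau \cite{ALY}. It starts from the fixed point equation of Bordenave and Guionnet \cite{BG}, which is tied to the stable law and is the source of the exceptional set. Rectangular L\'evy matrices behave differently, see \cite{Han}.

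Thus neither a finite variance nor the quarter circle law is responsible for Edelman's law, and one would like to know how far it extends. For a general law of infinite variance, the empirical distribution of the singular values need not have a non-degenerate limit under any scaling. The usual first step towards universality is then missing.

In this paper we show that, on the scale of moments, the threshold is the first moment. Any moment of order greater than one implies universality, and all moments of order less than one together do not. Here is the reason to expect this exponent. If a typical row has norm $R$, the smallest singular values should be of order at most $R/N$, while the bounded part of the entries moves them by an amount of order one. So the bounded part can randomize them when $R\ll N$, and this is essentially a first moment condition. We make this mechanism work with no information on the large entries beyond the bound on $R$. In particular they may be arbitrarily dependent within a row.

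Several ideas are borrowed. The use of the small entries as a source of noise comes from \cite{ALY,Lo}, and we extract this noise by a Bernoulli decomposition, as in \cite{AGKW}. Proving universality by verifying loop equations at the microscopic scale is the approach of Bourgade and Huang \cite{BH}, who treat the bulk and the soft edge. We identify the limit through its conditional laws. For that point of view see \cite{DHLM,As} in the bulk and \cite{MS} for the determinantal Bessel process. Our main new ingredients are Lemma \ref{lem:pos}, which yields loop equations without a prior local law, and Theorem \ref{thm:local}, a local law in which the matrix is compared only with itself.

\subsection{Main results}

We write $s_1\le\dots\le s_N$ for the singular values of a real $N\times N$ matrix. If $G_N$ has i.i.d.\ standard Gaussian entries, then $(\sqrt N s_j(G_N))_{j\ge1}$ converges in finite dimensional distributions to a sequence $(\mathfrak s_j)_{j\ge 1}$, see \cite{Ed,RR}, and
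\[
\P(\mathfrak s_1\le r)=1-\exp\left(-\frac{r^2}{2}-r\right),\qquad r\ge0 .
\]

\begin{defn}\label{def:univ}
For a random $N\times N$ matrix $D_N$ and $w>0$ set
\[
\rho_N(w)=\sum_{j=1}^N\frac{\sqrt w}{s_j(D_N)^2+w}.
\]
We say that $D_N$ has a \emph{universal hard edge} if there are deterministic $w_N>0$ such that, for every $k$,
\[
\rho_N(w_N)\,\big(s_1(D_N),\dots,s_k(D_N)\big)\longrightarrow(\mathfrak s_1,\dots,\mathfrak s_k)\quad\text{in distribution}.
\]
We say that \emph{the scale is deterministic} if moreover $\rho_N(w_N)/\E\rho_N(w_N)\to1$ in probability.
\end{defn}

The number $\rho_N(w)$ is $\pi/2$ times the density of singular values at the origin, smoothed at scale $\sqrt w$. In all our results this window contains a diverging number of singular values, so the normalization is the usual unfolding of the spectrum. In particular, if the hard edge is universal, the ratios $s_j/s_1$ converge jointly to $\mathfrak s_j/\mathfrak s_1$, a statement which involves no normalization.

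\begin{thm}\label{thm:iid}
Let $\xi$ be a non-constant real random variable and let the entries of $D_N$ be independent copies of $\xi$.
\begin{enumerate}
\item Suppose that $\E|\xi|^p<\infty$ for some $p>1$, or only that $\P(|\xi|>t)=O(t^{-1}(\log t)^{-101})$. Then $D_N$ has a universal hard edge. If $\E|\xi|^p<\infty$ for some $p>4/3$, the scale is deterministic.
\item Suppose that $\P(|\xi|>t)=t^{-a+o(1)}$ as $t\to\infty$, for some $a>0$. Then $D_N$ has a universal hard edge and the scale is deterministic.
\end{enumerate}
\end{thm}

The exponent $1$ in the first part cannot be lowered.

\begin{thm}\label{thm:sharp}
There exist a random variable $\xi$ with $\E|\xi|^p<\infty$ for all $p\in(0,1)$ and a sequence $N_k\to\infty$ such that, for all large $k$,
\[
\P\big(s_2(D_{N_k})>k\,s_1(D_{N_k})\big)\ge10^{-4}.
\]
Hence no normalization of $(s_1,s_2)$, random or deterministic, converges to $(\mathfrak s_1,\mathfrak s_2)$.
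\end{thm}

The first part of Theorem \ref{thm:iid} is a special case of a result for matrices with i.i.d.\ rows.

\begin{defn}\label{def:noise}
A random vector $x$ \emph{contains an $(L,\sigma)$-noise} if it can be realized as $x=y+b$, with $b_j=\varepsilon_j\beta_j$, in such a way that:
\begin{enumerate}
\item[(i)] the $\beta_j$ are i.i.d.\ with values in $[0,L]$ and $\E\beta_j^2=\sigma^2>0$, and the $\varepsilon_j$ are i.i.d.\ uniform signs, independent of $(y,\beta)$;
\item[(ii)] for each $j$, the variable $\beta_j$ is independent of $(x_l)_{l\ne j}$.
\end{enumerate}
\end{defn}

For example, if $y$ is any random vector and $\varepsilon$ is an independent vector of random signs, then $y+\sigma\varepsilon$ contains a $(\sigma,\sigma)$-noise.

\begin{thm}\label{thm:rows}
Let the rows of $D_N$ be independent copies of a random vector $x\in\R^N$, whose law may depend on $N$ in any way. Suppose that $x$ contains an $(L,\sigma)$-noise with $L/\sigma$ bounded, and that
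\[
\P\big(|x|\le\sigma N(\log N)^{-100}\big)\ge\frac12 .
\]
Then $D_N$ has a universal hard edge. If the same bound holds with $\sigma N^{3/4}(\log N)^{-100}$, the scale is deterministic.
\end{thm}

The noise has norm of order $\sigma\sqrt N$, so it may be smaller than the row by a factor $N^{-1/2+o(1)}$. Nothing is assumed on the mean, the covariance or the concentration of $y$. Theorems \ref{thm:iid} and \ref{thm:rows} are proven in Subsection \ref{sub:final}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\begin{rem}
The second part of Theorem \ref{thm:iid} covers the matrices of \cite{Lo} for every $a\in(0,2)$, with no exceptional set. Unlike \cite{Lo}, we give neither a rate of convergence nor a closed formula for the scale. Two further points remain open. We do not know whether $\E|\xi|<\infty$ alone suffices, since our condition is stronger by a power of a logarithm. We also do not know whether the scale is deterministic throughout the first part of Theorem \ref{thm:iid}.
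\end{rem}

\section{Preliminaries and sketch of the proof}
\subsection{Preliminaries}

Throughout, $N$ is large and
\[
\ell=\log N,\qquad\lambda=\ell^6,\qquad\delta=\ell^{-30}.
\]
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$. An event has \emph{overwhelming probability} if its complement has probability at most $e^{-c\ell^2}$. We write $D=D_N$, denote its rows by $x_i=y_i+b_i$, and let $B$ be the matrix with rows $b_i$. For $w>0$ set
\[
Q(w)=w(D^TD+w)^{-1},\qquad\Gamma(w)=(DD^T+w)^{-1},\qquad t_m(w)=\tr Q(w)^m,\qquad n(w)=t_1(w).
\]
Thus $n(w)=\sqrt w\rho_N(w)$ is a smooth count of the singular values below $\sqrt w$. We have $0\prec Q(w)\preceq I$. The matrix $Q(w)$ increases with $w$ and $Q(w)/w$ decreases.

A superscript $(i)$ refers to the $(N-1)\times N$ matrix $D^{(i)}$ obtained by deleting row $i$. The Sherman--Morrison and Schur formulas give
\begin{equation}\label{eq:schur}
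Q=Q^{(i)}-\frac{Q^{(i)}x_ix_i^TQ^{(i)}}{w+x_i^TQ^{(i)}x_i},\qquad\Gamma_{ii}=\frac1{w+x_i^TQ^{(i)}x_i}.
\end{equation}
Since $D^{(i)}$ has a kernel, we also have
\begin{equation}\label{eq:traces}
\max(1,n)\le n^{(i)}\le n+1,\qquad w\tr\Gamma=n,\qquad w\tr\Gamma^{(i)}=n^{(i)}-1,\qquad\Gamma^{(i)}_{ll}\le\Gamma_{ll}.
\end{equation}
Replacing a row changes $n$ by at most $1$. So for independent rows the Efron--Stein inequality gives
\begin{equation}\label{eq:var}
\operatorname{Var}n(w)\le N .
\end{equation}
Finally, if $c$ is column $j$ of $D^{(i)}$ and $D'$ is $D^{(i)}$ without this column, then
\begin{equation}\label{eq:col}
Q^{(i)}_{jj}=\frac{w}{w+c^TMc},\qquad\text{where}\qquad w\Gamma^{(i)}\preceq M:=w(D'D'^T+w)^{-1}\preceq I .
\end{equation}

All our positive results follow from one criterion.

\begin{assumption}\label{ass}
The rows of $D$ are i.i.d.\ and contain an $(L,\sigma)$-noise, where $L,\sigma$ may depend on $N$. There is a deterministic $w_0=w_0(N)$ such that, with probability at least $1-\delta$, we have $n(w_0)\ge\ell^4$ and
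\begin{equation}\label{eq:ass}
\max\Big\{w,\ L^2\max_jQ^{(i)}_{jj}(w)\Big\}\le\delta\sigma^2n^{(i)}(w)
\end{equation}
for all $i$ and all $0<w\le\lambda w_0$.
\end{assumption}

The first bound in \eqref{eq:ass} says that the noise is large compared with the spacing of the singular values. The second is a weak form of delocalization.

\begin{thm}\label{thm:crit}
Under Assumption \ref{ass}, $D$ has a universal hard edge, with $w_N=w_0$.
\end{thm}

We end this subsection with two lemmas on noise.

\begin{lem}\label{lem:bern}
Let $I_1,I_2$ be Borel sets with $\P(\xi\in I_1),\P(\xi\in I_2)\ge p>0$. Suppose that $0<d\le|u-v|/2\le L$ for all $u\in I_1$, $v\in I_2$. Then a vector of independent copies of $\xi$ contains an $(L,\sigma)$-noise with $2pd^2\le\sigma^2\le2pL^2$.
\end{lem}
\begin{proof}
The law of $\xi$ can be written as $(1-2p)\mu_0+p\mu_1+p\mu_2$, where $\mu_1,\mu_2$ are its conditional laws on $I_1,I_2$. Independently for each $j$, with probability $1-2p$ take $y_j\sim\mu_0$ and $\beta_j=0$. Otherwise draw $u\sim\mu_1$, $v\sim\mu_2$ and take $y_j=(u+v)/2$, $\beta_j=|u-v|/2$.
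\end{proof}

\begin{lem}\label{lem:ball}
Let $x$ be a vector of dimension at most $N$ which satisfies condition (i) of Definition \ref{def:noise}. Let $0\preceq M\preceq I$ be deterministic, let $J$ be a set of indices and put $m=\sum_{j\in J}M_{jj}$. If
\[
m\ge\ell^2\qquad\text{and}\qquad L^2\max_{j\in J}M_{jj}\le\ell^{-4}\sigma^2m,
\]
then $x^TMx\ge\sigma^2m/8$ with overwhelming probability.
\end{lem}
\begin{proof}
Let $u=\ell^2/(\sigma^2m)$ and let $g$ be an independent centered Gaussian vector with covariance $M$. Averaging first over the signs, we get
\[
\E e^{-ux^TMx/2}=\E e^{\mathrm i\sqrt u\langle g,x\rangle}\le\E_g\prod_{j\in J}\E_\beta|\cos(\sqrt u\beta_jg_j)| .
\]
Outside an event of probability $2Ne^{-\ell^2/2}$, we have $\sqrt uL|g_j|\le1$ for all $j\in J$. The product is then at most $\exp(-u\sigma^2\sum_{J}g_j^2/4)$. The mean of this exponential is $\det(I+u\sigma^2M_{JJ}/2)^{-1/2}$, which is at most $e^{-u\sigma^2m/8}=e^{-\ell^2/8}$ because $u\sigma^2\le1$. By Markov's inequality,
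\[
\P(x^TMx\le\sigma^2m/8)\le e^{\ell^2/16}\big(e^{-\ell^2/8}+2Ne^{-\ell^2/2}\big).\qedhere
\]
\end{proof}

We apply this lemma to a row, given the other rows, and to a column, given the other columns. The second use is allowed because, by (ii), a column still satisfies (i) after this conditioning.

\subsection{Sketch of the proof}

The proof of Theorem \ref{thm:crit} has three steps.
\begin{itemize}
\item \textbf{First step.} We integrate by parts with respect to the noise, along vector fields that move the small singular values. This gives the loop equations of the Gaussian hard edge, with an extra force given by the overlaps $\langle u_j,Bv_j\rangle$ of the noise with the singular vectors. All dependence on the unknown vectors $y_i$ sits in this force. We expand a weighted sum of squares of overlaps over pairs of rows, and find that pairs of distinct rows contribute a nonpositive amount, whatever the law of the rows. The diagonal terms are small, so the force is negligible. This is Section \ref{sec:loop}.
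\item \textbf{Second step.} One of the loop equations says that $\rho_N(w)$ is nearly independent of $w$. In Section \ref{sec:local} we integrate it over all scales, from $w_0$ down to a scale containing a large but bounded number of singular values.
\item \textbf{Third step.} Every limit of the rescaled singular values solves the exact loop equations and has a prescribed asymptotic density. In Section \ref{sec:unique} we deduce the conditional law of the first $M$ points given the others. It is monotone in the other points, and this forces uniqueness. The Gaussian matrix then identifies the limit.
\end{itemize}

\section{Approximate loop equations for matrices with i.i.d.\ rows}\label{sec:loop}
\subsection{A positivity inequality}

The next lemma assumes nothing on the relation between $b_i$ and $x_i$.

\begin{lem}\label{lem:pos}
Let $(x_i,b_i)_{i\le N}$ be i.i.d.\ pairs of vectors in $\R^N$, with $b_i$ bounded, and fix $w>0$. Let $\omega_i=\omega\big((D^{(i)})^TD^{(i)}\big)$ for a measurable function $\omega$ with values in $\{0,1\}$, and let $\Omega=\operatorname{diag}(\omega_i)$. Then
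\[
\E\big\|\Gamma^{1/2}\Omega BQ^{1/2}\big\|_{\HS}^2\le\E\sum_i\omega_i\Gamma_{ii}\,b_i^TQb_i .
\]
\end{lem}
\begin{proof}
The squared norm equals $\sum_{i,k}\omega_i\omega_k\Gamma_{ik}b_i^TQb_k$. So it suffices to prove that $\E[\omega_1\omega_2\Gamma_{12}b_1^TQb_2]\le0$.

Condition on the rows $3,\dots,N$ and let $Q_0$ be the matrix $Q$ built from them. Then $\omega_1\omega_2=g(x_2)g(x_1)$ for a single function $g$. For $i=1,2$ put
\[
h_i=(w+x_i^TQ_0x_i)^{1/2},\qquad z_i=h_i^{-1}Q_0^{1/2}x_i,\qquad c_i=Q_0^{1/2}b_i,\qquad u_i=c_i-\langle c_i,z_i\rangle z_i ,
\]
and let $\gamma=\langle z_1,z_2\rangle$. Let $X$ be the matrix with rows $x_1,x_2$. The upper left $2\times2$ block of $\Gamma$ is $(w+XQ_0X^T)^{-1}$, and $Q=Q_0-Q_0X^T(w+XQ_0X^T)^{-1}XQ_0$. Hence
\[
\Gamma_{12}=\frac{-\gamma}{h_1h_2(1-\gamma^2)},\qquad
b_1^TQb_2=c_1^T\left(I-\frac{z_1z_1^T+z_2z_2^T-\gamma z_1z_2^T-\gamma z_2z_1^T}{1-\gamma^2}\right)c_2 .
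\]
Expanding both sides, one checks that
\[
b_1^TQb_2=\langle u_1,u_2\rangle+\frac{\gamma\langle u_1,z_2\rangle\langle u_2,z_1\rangle}{1-\gamma^2}.
\]
Since $|\gamma|<1$, we obtain
\begin{equation}\label{eq:series}
-\Gamma_{12}b_1^TQb_2=\frac1{h_1h_2}\sum_{k\ge0}\Big(\gamma^{2k+1}\langle u_1,u_2\rangle+k\gamma^{2k}\langle u_1,z_2\rangle\langle u_2,z_1\rangle\Big).
\end{equation}
We have $1-\gamma^2\ge w/(h_1h_2)$ and $|u_i|\le|c_i|$. Also $|\langle u_1,z_2\rangle|=|\langle c_1,z_2-\gamma z_1\rangle|\le|c_1|\sqrt{1-\gamma^2}$, and likewise with the indices exchanged. So the series of absolute values in \eqref{eq:series} is at most $2|b_1||b_2|/w$, and we may take expectations term by term.

Consider the tensor
\[
T_k=\E\big[g(x_1)h_1^{-1}\,z_1^{\otimes(2k+1)}\otimes u_1\big],
\]
and let $S$ exchange its last two slots. The two rows are i.i.d., so the $k$-th term of \eqref{eq:series}, multiplied by $\omega_1\omega_2$, has conditional mean
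\[
|T_k|^2+k\langle T_k,ST_k\rangle .
\]
The symmetrization $\mathrm{Sym}$ over all $2k+2$ slots is an orthogonal projection, and $T_k$ is symmetric in its first $2k+1$ slots. Therefore
\[
0\le(2k+2)\langle T_k,\mathrm{Sym}\,T_k\rangle=|T_k|^2+(2k+1)\langle T_k,ST_k\rangle .
\]
It follows that $|T_k|^2+k\langle T_k,ST_k\rangle\ge\frac{k+1}{2k+1}|T_k|^2\ge0$.
\end{proof}

\subsection{Statement of the loop equations}

Fix $w>0$ and consider functions of the form
\[
f=F\big(t_1(w),\dots,t_r(w),n(\lambda w)\big)
\]
with $F$ smooth. For an integer $p\ge1$ define
\begin{equation}\label{eq:Lp}
\cL_pf=d_pF-2\sum_{m=1}^rm(t_{m+p}-t_{m+p+1})\partial_mF-2\eta_p\partial_{r+1}F,
\end{equation}
where
\begin{equation}\label{eq:dp}
d_p=\sum_{k=1}^pt_kt_{p+1-k}-\sum_{k=1}^{p-1}t_kt_{p-k}-p(t_p-t_{p+1}),\qquad\eta_p=\tr\big[Q(w)^pQ(\lambda w)(I-Q(\lambda w))\big].
\end{equation}
We write $\dot n(w)=wn'(w)=t_1(w)-t_2(w)$. Note that
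\begin{equation}\label{eq:eta}
0\le\eta_p\le\min\{n(w),\dot n(\lambda w)\}.
\end{equation}

Replacing $D,L,\sigma$ by $D/\sqrt w,L/\sqrt w,\sigma/\sqrt w$ reduces matters to $w=1$. In that case $\cL_pf$ is a divergence:
\begin{equation}\label{eq:div}
\cL_pf=\sum_{i,j}\frac{\partial}{\partial D_{ij}}\big(f\,(DQ^p)_{ij}\big).
\end{equation}
Indeed, $\partial Q/\partial D_{ij}=-Q(e_jx_i^T+x_ie_j^T)Q$ and $D^TDQ=I-Q$. With $t_0=N$, the divergence of $DQ^p$ is therefore
\[
Nt_p-p(t_p-t_{p+1})-\sum_{k=1}^p(t_{k-1}-t_k)t_{p+1-k}=d_p .
\]
Along the field $DQ^p$ the matrix $D^TD$ has derivative $2D^TDQ^p$, which gives the other terms of \eqref{eq:Lp}.

\begin{prop}\label{prop:loop}
Suppose that Assumption \ref{ass} holds. Fix $p\ge2$ and $r\ge1$, and let $w\le w_0$. Suppose that $F$ vanishes when its last variable is at most $\ell^2$. Suppose also that $F$ and its partial derivatives of order at most two are bounded by $\kappa(1+t_1)^{-2}$ on the set where $0\le t_m\le t_1$ for all $m$. Then
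\[
|\E\cL_pf|\le C_{p,r}\,\kappa\,\ell^{-6}.
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:loop}}

We take $w=1$. Let $\omega_i$ be the indicator that \eqref{eq:ass} holds for the index $i$ at the two scales $1$ and $\lambda$. It is a function of $(D^{(i)})^TD^{(i)}$. We estimate
\[
\mathcal T=\E\big[f\tr(B^T\Omega DQ^p)\big]=\sum_i\E\big[\omega_if\,b_i^TQ^px_i\big]
\]
in two ways.

\emph{Estimates for one row.} Fix $i$ and condition on $D^{(i)}$, with $\omega_i=1$. Write $x=y+b$ for row $i$, with coordinates $b_j=\varepsilon_j\beta_j$, and set
\[
Q_0=Q^{(i)}(1),\qquad n_0=\tr Q_0,\qquad v_j=Q_0^{1/2}e_j,\qquad\Delta=\sum_j(\beta_j^2-\sigma^2)v_jv_j^T .
\]
By \eqref{eq:ass}, $L^2|v_j|^2\le\delta\sigma^2n_0$. The summands of $\Delta$ are independent and centered. Their norms are at most $\delta\sigma^2n_0$, and their mean square norms add up to at most $L^2\sigma^2\sum_j|v_j|^4\le\delta\sigma^4n_0^2$. By the scalar and matrix Bernstein inequalities \cite[Theorem 1.4]{Tr}, with overwhelming probability
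\begin{equation}\label{eq:mask}
\|\Delta\|+\max_{0\le k<p}|\tr(Q_0^k\Delta)|\lesssim\ell\sqrt\delta\,\sigma^2n_0,\qquad\text{and hence}\qquad\sum_j\beta_j^2|v_j|^2\le2\sigma^2n_0 .
\end{equation}
Hoeffding's inequality for the vector $\sum_j\varepsilon_j\beta_jv_j$ then gives, with overwhelming probability,
\begin{equation}\label{eq:bQb}
b^TQb\le b^TQ_0b\le\ell^2\sigma^2n_0 .
\end{equation}
The bound $b^TQ_0b\le N^2\sigma^2n_0$ always holds.

\emph{The quantity $\mathcal T$ is small.} Put $H=\|\Gamma^{1/2}\Omega BQ^{1/2}\|_{\HS}$. For $K\ge1$ apply Lemma \ref{lem:pos} with the weights $\omega_i\mathbf 1\{n^{(i)}\le K\}$. They coincide with the $\omega_i$ when $1+n\le K$. If one of them is nonzero, then $\tr\Gamma=n\le K$. So \eqref{eq:bQb} gives
\[
\E\big[H^2\mathbf 1\{1+n\le K\}\big]\lesssim\ell^2\sigma^2K^2 .
\]
Summing over dyadic $K\le2(N+1)$, we get $\E[H^2/(1+n)^2]\lesssim\ell^3\sigma^2$.

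Now $DQ^p=\Gamma^{1/2}(DQ^{p-1})Q^{1/2}$, and $\|DQ^{p-1}\|_{\HS}^2\le n$ because $p\ge2$. If $H\ne0$, then some $\omega_i$ equals $1$, and \eqref{eq:ass} gives $(1+n)^{-1}\le\delta\sigma^2$. Therefore
\begin{equation}\label{eq:Tsmall}
|\mathcal T|\le\kappa\,\E\frac{H}{(1+n)^{3/2}}\lesssim\kappa\,\ell^{3/2}\sqrt\delta\,\sigma^2 .
\end{equation}

\emph{Integration by parts.} We return to the conditioning on $D^{(i)}$. If $n^{(i)}(\lambda)\le\ell^2$, then $f$ vanishes for every value of row $i$, and \eqref{eq:row} below is trivial. Otherwise Lemma \ref{lem:ball} applies to $M=Q^{(i)}(\lambda)$, which satisfies $Q_0\preceq M\preceq\lambda Q_0$. Set
\[
z=Q_0^{1/2}x,\qquad h=(1+|z|^2)^{1/2}=\Gamma_{ii}^{-1/2}.
\]
With overwhelming probability $h^2\ge\sigma^2n_0/(8\lambda)$, and so
\begin{equation}\label{eq:step}
L\max_j|v_j|\le\sqrt{8\delta\lambda}\;h .
\end{equation}

We regard everything as a function of $z\in\R^N$. By \eqref{eq:schur}, $Q=Q_0^{1/2}\Pi Q_0^{1/2}$ with $\Pi=I-h^{-2}zz^T$. Hence
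\[
f\,(DQ^p)_{ij}=\langle v_j,G(z)\rangle,\qquad G(z)=fh^{-2}(\Pi Q_0)^{p-1}z=\sum_{k=0}^{p-1}g_k(z)Q_0^kz .
\]
Here $g_k$ is $fh^{-2}$ times a fixed polynomial in the quantities $h^{-2}\langle z,Q_0^mz\rangle$. Each $t_m-\tr Q_0^m$ is such a polynomial too. The derivatives of order $s$ of these quantities are $O(h^{-s})$ in operator norm. Moreover
\[
n(\lambda)=n^{(i)}(\lambda)-\frac{\langle z',Mz'\rangle}{\lambda+|z'|^2},\qquad z'=(MQ_0^{-1})^{1/2}z,
\]
where $M$ and $Q_0$ commute and $I\preceq MQ_0^{-1}\preceq\lambda I$. So the derivatives of order $s\ge1$ of $n(\lambda)$ are $O(\lambda^{s/2}h^{-s})$. Since $1+n\ge n_0$ for every $z$, we conclude that for $s=0,1,2$
\begin{equation}\label{eq:der}
\|\nabla^sg_k\|\lesssim\kappa\lambda n_0^{-2}h^{-2-s},\qquad\|\nabla^sG\|\lesssim\kappa\lambda n_0^{-2}h^{-1-s}.
\end{equation}
The contribution of row $i$ to \eqref{eq:div} is
\[
\operatorname{div}_i:=\sum_j\langle v_j,\nabla G(z)v_j\rangle=\tr(Q_0\nabla G(z)).
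\]

Flipping $\varepsilon_j$ preserves the law, so
\[
\E\sum_jb_j\langle v_j,G(z)\rangle=\E\sum_j\tfrac12b_j\big\langle v_j,G(z)-G(z-2b_jv_j)\big\rangle .
\]
Suppose that \eqref{eq:mask} and \eqref{eq:step} hold. Then $h$ changes by a factor $1+o(1)$ on each segment from $z$ to $z-2b_jv_j$. By Taylor's formula and \eqref{eq:der}, the sum on the right equals
\[
\sum_j\beta_j^2\langle v_j,\nabla Gv_j\rangle+O\Big(\frac{\kappa\lambda}{n_0^2h^3}\sum_j\beta_j^3|v_j|^3\Big)
=\sigma^2\operatorname{div}_i+\tr(\Delta\nabla G)+O\Big(\frac{\kappa\lambda\sqrt{\delta\lambda}\,\sigma^2}{n_0h^2}\Big).
\]
As $\nabla G=\sum_k(g_kQ_0^k+Q_0^kz\nabla g_k^T)$, the bounds \eqref{eq:mask} and \eqref{eq:der} give
\[
|\tr(\Delta\nabla G)|\lesssim\frac{\kappa\lambda\ell\sqrt\delta\,\sigma^2}{n_0h^2}.
\]
If \eqref{eq:mask} or \eqref{eq:step} fails, both the sum and $\sigma^2\operatorname{div}_i$ are still $O(N\kappa\lambda\sigma^2)$, by \eqref{eq:der} with $s=1$. Since $\lambda\sqrt{\delta\lambda}=\ell^{-6}$, removing the conditioning yields
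\begin{equation}\label{eq:row}
\Big|\E\big[\omega_i\big(f\,b_i^TQ^px_i-\sigma^2\operatorname{div}_i\big)\big]\Big|\lesssim\kappa\sigma^2\Big(\ell^{-6}\,\E\frac{\Gamma_{ii}}{n^{(i)}}+N^{-2}\Big).
\end{equation}

By \eqref{eq:traces}, $\sum_i\Gamma_{ii}/n^{(i)}\le1$. So \eqref{eq:Tsmall} and \eqref{eq:row} give $|\E\sum_i\omega_i\operatorname{div}_i|\lesssim\kappa\ell^{-6}$. Finally, \eqref{eq:der} holds for every $D^{(i)}$, so that always
\[
\sum_i|\operatorname{div}_i|\lesssim\kappa\lambda\sum_i\frac{\Gamma_{ii}}{n^{(i)}}\le\kappa\lambda .
\]
All the $\omega_i$ equal $1$ with probability at least $1-\delta$. Removing them thus costs $O(\kappa\lambda\delta)$, and the proof is complete.\qed

\section{Local law at the optimal scale}\label{sec:local}

In this section Assumption \ref{ass} is in force. Set
\[
\rho=\frac{n(w_0)}{\sqrt{w_0}},\qquad\theta(w)=\frac{2t_2(w)}{t_1(w)}-1\in[-1,1].
\]
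A dot denotes the derivative in $u=\log w$. We have
\begin{equation}\label{eq:ode}
\dot n=\frac{1-\theta}2\,n,\qquad\frac{d}{du}\log\frac{n(w)}{\sqrt w}=-\frac\theta2 .
\end{equation}
Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
\zeta_K(w)=\chi\big(n(w)/K\big)\,\chi\big(n(\lambda w)/\ell^2\big),\qquad U=[\log w_0-3\ell,\ \log w_0].
\]
The function $\zeta_K$ is nondecreasing in $w$.

\begin{thm}[Local law]\label{thm:local}
There are constants $C,K_0$ such that for all $K\ge K_0$, possibly depending on $N$,
\begin{equation}\label{eq:var-theta}
\E\int_U|\theta|\zeta_K\,du\le C\Big(\frac1K+\frac1\ell\Big).
\end{equation}
Moreover, for $0<\epsilon\le1/2$, with probability at least $1-C\epsilon^{-1}(K^{-1}+\ell^{-1})$,
\begin{equation}\label{eq:local}
\Big|\log\frac{n(w)}{\rho\sqrt w}\Big|\le\epsilon\qquad\text{whenever}\qquad4K\le\rho\sqrt w\le n(w_0).
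\end{equation}
\end{thm}
\begin{proof}
Write $\zeta=\zeta_K$ and $W=n/(1+n\ell^{-2})$. On the support of $\zeta$ we have $n\ge K$ and $1/2\le W\le\min(n,\ell^2)$. Proposition \ref{prop:loop} applies with $p=2$ to
\[
f=\theta Wn^{-2}\zeta,
\]
with $\kappa\lesssim\ell^2$.

We compute the terms of \eqref{eq:Lp}. By \eqref{eq:dp}, $d_2=n^2\theta+O(n)$. The partial derivatives of $\theta Wn^{-2}$ are $O(Wn^{-3})$, and their coefficients are $O(n)$. The partial derivatives of $\zeta$ are nonnegative. Their coefficients are at most $2\dot n(w)$ and $2\dot n(\lambda w)$ in absolute value, by \eqref{eq:eta} and since $t_3-t_4\le t_1-t_2$. Hence
\[
\cL_2f=W\theta^2\zeta+O\Big(\frac{W|\theta|\zeta}{n}+\frac{W\zeta}{n^2}+\frac{\dot\zeta}K\Big).
\]
We absorb the first error by Young's inequality, use $W\le n$, and integrate over $U$. Since $\int_U\dot\zeta\,du\le1$, this gives
\[
A_1:=\E\int_UW\theta^2\zeta\,du\lesssim A_2+\frac1K+\ell^{-3},\qquad\text{where}\quad A_2:=\E\int_U\frac\zeta n\,du .
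\]
By \eqref{eq:ode}, at each scale either $\theta>1/2$ or $\dot n\ge n/4$. Thus
\[
\frac\zeta n\le\frac{8W\theta^2\zeta}K+\frac{4\dot n}{n^2}\mathbf 1\{n\ge K\},\qquad\text{and so}\qquad A_2\le\frac{8A_1+4}{K}.
\]
For $K_0$ large, the two inequalities give $A_1+A_2\lesssim K^{-1}+\ell^{-3}$. Now \eqref{eq:var-theta} follows from
\[
|\theta|\le W\theta^2+W^{-1}=W\theta^2+n^{-1}+\ell^{-2}.
\]

By Markov's inequality, with the stated probability we have $\int_U|\theta|\zeta\,du\le\epsilon$ and $n(w_0)\ge\ell^4$. We prove \eqref{eq:local} on this event by continuity, starting from $w_0$, where the left side vanishes. Suppose that the bound holds on $[w,w_0]$, with $\rho\sqrt w\ge4K$. Then $\log w\in U$, because $n(w_0)\le N$. For $w'\in[w,w_0]$ we have $n(w')\ge2K$ and $n(\lambda w')\ge\min(\ell^4,2K\ell^3)$, so $\zeta(w')=1$. By \eqref{eq:ode}, the bound then holds on $[w,w_0]$ with $\epsilon/2$ in place of $\epsilon$. Hence it extends to the whole range.
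\end{proof}

\section{Uniqueness for the limiting loop equations}\label{sec:unique}

No matrix appears in this section, and $0\le x_1\le x_2\le\cdots$ denotes a random sequence of real numbers. Put $q(x)=1/(1+x)$ and $t_m=\sum_jq(x_j)^m$. For $F=F(t_1,\dots,t_r)$ define $\cL_pF$ by \eqref{eq:Lp}, without the last term.

\begin{thm}\label{thm:unique}
There is at most one law of $(x_j)$ such that $x_j/j^2\to\pi^2/4$ almost surely and $\E\cL_pF=0$ for all $p\ge2$, $r\ge1$ and $F\in C_c^\infty(\R^r)$.
\end{thm}

In the next two subsections $(x_j)$ has such a law.

\subsection{General vector fields and simplicity of the points}

For a smooth function $V$ with $V(0)=0$ set
\[
\cL_VF=\sum_jV(x_j)\frac{\partial F}{\partial x_j}+d_VF,\qquad
d_V=\sum_j\Big(V'(x_j)-\frac{V(x_j)}{2x_j}\Big)+\sum_{i<j}\frac{V(x_i)-V(x_j)}{x_i-x_j},
\]
where the quotients are extended by continuity. The identity
\[
\frac{q(x)^m-q(y)^m}{x-y}=-\sum_{k=1}^mq(x)^kq(y)^{m+1-k}
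\]
shows that $\cL_V=\cL_p$ for $V=2xq^p=2(q^{p-1}-q^p)$.

Let $\mathcal H=\{q\,g(q):g\in C^\infty[0,1]\}$. This class contains $C_c^\infty[0,\infty)$. Call $F$ \emph{admissible} if it is a smooth function of $t_1$ and of finitely many sums $\sum_jh(x_j)$ with $h\in\mathcal H$, and vanishes for large $t_1$. We claim that
\begin{equation}\label{eq:general}
\E\cL_VF=0\qquad\text{for admissible $F$ and $V\in C_c^\infty[0,\infty)$ with $V(0)=0$.}
\end{equation}
Such a $V$ has the form $2xq^2g(q)$ with $g\in C^\infty[0,1]$. If all the functions $g$ in $V$ and $F$ are polynomials, the identity is the hypothesis, by linearity and since $t_m\le t_1$. In general we approximate them by polynomials in $C^1[0,1]$. The one point terms in $\cL_VF$ then converge with errors $o(1)q(x_j)$, and the two point terms with errors $o(1)q(x_i)q(x_j)$. As $t_1$ is bounded on the support of $F$, the claim follows.

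\begin{lem}\label{lem:simple}
Almost surely $0<x_1<x_2<\cdots$.
\end{lem}
\begin{proof}
Let $F=F(t_1)\ge0$ be admissible and let $g\in C_c^\infty(\R)$ satisfy $g(t)=t$ near $0$. Take $V(x)=\epsilon g(x/\epsilon)$ in \eqref{eq:general} and let $\epsilon\to0$. Then $V\to0$ uniformly, while $V'$ stays bounded and tends to the indicator of $\{0\}$. If $m$ is the number of points at $0$, dominated convergence gives $\E[Fm^2/2]=0$. So $m=0$.

Next let $V,h\in C_c^\infty(0,\infty)$ and apply \eqref{eq:general} to $F\sum_jh(x_j)$. With $\Phi(x,y)=V(x)h(y)$ the result reads
\[
\E\sum_j\Big(\cL_{\Phi(\cdot,x_j)}F+F\,\partial_2\Phi(x_j,x_j)\Big)=0 .
\]
By linearity and approximation in $C^1$, this holds for all $\Phi\in C_c^\infty((0,\infty)^2)$. Take $\Phi(x,y)=\epsilon g((x-y)/\epsilon)h(x)$ with $h\ge0$, and let $\epsilon\to0$. If $m_j$ is the multiplicity of the point $x_j$, we obtain
\[
\E\Big[F\sum_jh(x_j)\Big(\frac{m_j(m_j+1)}2-1\Big)\Big]=0 .
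\]
So all the multiplicities equal $1$.
\end{proof}

\subsection{The conditional laws}

\begin{lem}\label{lem:dlr}
Given $(x_j)_{j>M}$, the vector $(x_1,\dots,x_M)$ has a density on $(0,\infty)^M$ proportional to
\[
P(x_1,\dots,x_M)=\prod_{i\le M}x_i^{-1/2}\prod_{i<k\le M}(x_k-x_i)_+\prod_{i\le M<j}\Big(1-\frac{x_i}{x_j}\Big)_+ .
\]
\end{lem}
\begin{proof}
Fix $T>0$, disjoint compact intervals $J_1<\dots<J_M$ in $(0,T)$, and smooth functions $\psi_k$ supported in the interior of $J_k$. Fix $m\le M$ and a smooth $V$ supported in $J_m$, equal to $1$ on the support of $\psi_m$.

Let $\mathcal F$ be the $\sigma$-field generated by the sums $\sum_jh(x_j)$ with $h\in\mathcal H$ constant on $J_m$. It determines the points outside $J_m$ and the number of points in $J_m$. If $Z$ is a bounded smooth function of finitely many of these sums, then $\cL_V(ZF)=Z\cL_VF$. So \eqref{eq:general} and a monotone class argument give $\E[Z\cL_VF]=0$ for every bounded $\mathcal F$-measurable $Z$.

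We choose
\[
Z=Z'\,\mathbf 1\{x_k\in J_k\text{ for all }k\le M,\ x_{M+1}>T\}\prod_{k\le M,\,k\ne m}\psi_k(x_k),\qquad F=F_0(t_1)\sum_j\psi_m(x_j).
\]
Here $Z'$ is a bounded function of $(x_j)_{j>M}$ which vanishes when $\sum_{j>M}q(x_j)$ exceeds a constant, and the cutoff $F_0$ equals $1$ on a sufficiently long interval. Where $Z\ne0$ we have
\[
\cL_VF=\psi_m'(x_m)+\psi_m(x_m)\Big(-\frac1{2x_m}+\sum_{j\ne m}\frac1{x_m-x_j}\Big)=\frac{\partial_m(\psi_mP)}{P}.
\]

Let $\nu$ be the conditional law in the statement and $\psi=\prod_k\psi_k(x_k)$. We have shown that $\int\partial_m(\psi P)P^{-1}d\nu=0$ almost surely on $\{x_{M+1}>T\}$. Let $T$, the intervals and the $\psi_k$ run through countable dense families. It follows that almost surely $P^{-1}\nu$ has zero distributional gradient on
\[
\{0<x_1<\dots<x_M<x_{M+1}\},
\]
where $P$ is smooth and positive. This open set is connected, and it has full $\nu$-measure by Lemma \ref{lem:simple}.
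\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

We use Preston's inequality \cite{Pr}. It states that if two probability densities $P,\tilde P$ on $(0,\infty)^M$ satisfy
\begin{equation}\label{eq:holley}
P(a)\tilde P(b)\le P(a\wedge b)\tilde P(a\vee b)\qquad\text{for all }a,b,
\end{equation}
then $\int\varphi P\le\int\varphi\tilde P$ for every bounded coordinatewise nondecreasing $\varphi$.

Let $(x_j)$ and $(x_j')$ be independent sequences which both satisfy the hypotheses, and put $\tilde x_j=(1+\epsilon)x_j'$. The conclusion of Lemma \ref{lem:dlr} is invariant under dilations, so it holds for $(\tilde x_j)$ too. By the growth hypothesis, the event
\[
\mathcal E_M=\{x_j\le\tilde x_j\text{ for all }j>M\}
\]
has probability tending to $1$ as $M\to\infty$.

For $s\le s'$ and $t\le t'$ one has
\[
(t'-s)_+(t-s')_+\le(t-s)_+(t'-s')_+ .
\]
Applying this to each two point factor in Lemma \ref{lem:dlr}, we see that on $\mathcal E_M$ the two conditional densities satisfy \eqref{eq:holley}. Hence, for a continuous nondecreasing function $\varphi$ of the first $k\le M$ points, with values in $[0,1]$,
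\[
\E\varphi(x)\le\E\varphi((1+\epsilon)x')+\P(\mathcal E_M^c).
\]
Let $M\to\infty$ and then $\epsilon\to0$. By symmetry $\E\varphi(x)=\E\varphi(x')$, and such functions determine the law.\qed

\section{Establishing universality of the least singular value}

\subsection{Verification of the assumption for a dense noise}

We first show that a bound on the norm of a typical row forces many small singular values.

\begin{lem}\label{lem:typ}
Suppose that the rows are i.i.d.\ with $\P(|x_1|\le R)\ge1/2$. Let $w\le R^2$ and $1\le\Lambda\le N$. With probability $1-O(\ell^2/\Lambda)$, at least $N/4$ indices $i$ satisfy
\begin{equation}\label{eq:typ}
\frac1{\Gamma_{ii}(w)}\le\Lambda\Big(w+\frac{R^2(1+n(w))}N\Big).
\end{equation}
On this event,
\begin{equation}\label{eq:lower}
1+n(w)\ge\frac{N\sqrt w}{8\Lambda R}.
\end{equation}
\end{lem}
\begin{proof}
Let $\Sigma=\E[x_1x_1^T\mathbf 1\{|x_1|\le R\}]$ and $\eta=R^2\ell^2/N$. The matrices
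\[
(\Sigma+\eta)^{-1/2}\big(x_lx_l^T\mathbf 1\{|x_l|\le R\}+\eta\big)(\Sigma+\eta)^{-1/2},\qquad l\ne i,
\]
are independent and positive, with mean $I$ and norm at most $1+N\ell^{-2}$. By the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}, their sum is at least $\frac{N-1}2I$ with overwhelming probability. Then $\frac N3\Sigma\preceq(D^{(i)})^TD^{(i)}+R^2\ell^2$, and \eqref{eq:schur} gives
\[
\E\big[\Gamma_{ii}^{-1}\mathbf 1\{|x_i|\le R\}\,\big|\,D^{(i)}\big]\le w+\tr(\Sigma Q^{(i)})\le4w+\frac{3R^2\ell^2n^{(i)}}N .
\]
So the probability that $|x_i|\le R$ and \eqref{eq:typ} fails is $O(\ell^2/\Lambda)$. By Markov's inequality there are at most $N/8$ such indices with probability $1-O(\ell^2/\Lambda)$. With overwhelming probability at least $3N/8$ rows have norm at most $R$. This proves the first claim.

Now sum $w\Gamma_{ii}$ over the indices satisfying \eqref{eq:typ}. According to which term in \eqref{eq:typ} is larger, we get $n\ge N/(8\Lambda)$ or $n(1+n)\ge N^2w/(8\Lambda R^2)$. Both imply \eqref{eq:lower}.
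\end{proof}

\begin{prop}\label{prop:dense}
Suppose that the rows are i.i.d.\ and contain an $(L,\sigma)$-noise with $L\lesssim\sigma$. Suppose that $\P(|x_1|\le\sigma N/\tau)\ge1/2$ for some $\tau\in[\ell^{100},\sqrt N]$. Then Assumption \ref{ass} holds with $\sqrt{w_0}=\sigma\tau\ell^{-75}$. Moreover $n(w_0)\gtrsim\tau^2\ell^{-108}$ with probability tending to one.
\end{prop}
\begin{proof}
We may take $\sigma=1$. Apply Lemma \ref{lem:typ} with $R=N/\tau$ and $\Lambda=\ell^{33}$, at $w=1$ and at $w=w_0$. With probability $1-O(\ell^{-31})$,
\[
n(1)\gtrsim\ell^{67},\qquad n(w_0)\gtrsim\tau^2\ell^{-108}.
\]
For $w\le\lambda w_0$, monotonicity gives $n^{(i)}(w)/w\ge n(w_0)/(\lambda w_0)\gtrsim\ell^{36}$. This is the first bound in \eqref{eq:ass}.

For $w\ge1$ the second bound follows from $Q^{(i)}_{jj}\le1$ and $n^{(i)}(w)\ge n(1)$. For $w\le1$ we use \eqref{eq:col} at scale $1$, where $\tr M\ge n(1)-1$. We apply Lemma \ref{lem:ball} to the column $c$, with $J$ the set of all indices. After discarding an event of probability $N^2e^{-c\ell^2}$, we get for all $i,j$
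\[
Q^{(i)}_{jj}(w)\le Q^{(i)}_{jj}(1)\le\frac8{\tr M}\lesssim\ell^{-67}.
\]
Since $n^{(i)}(w)\ge1$, the proof is complete.
\end{proof}

\subsection{Verification of the assumption for entries with a tail exponent}

For very heavy tails the bounded part of the entries is too small to serve as noise. We use instead a sparse noise made of large entries.

\begin{prop}\label{prop:tail}
Let $\P(|\xi|>t)=t^{-a+o(1)}$ with $a\in(0,2)$, and let $D$ have i.i.d.\ entries with the law of $N^{-1/a}\xi$. Then Assumption \ref{ass} holds, and $n(w_0)\ge N^{2/3}$ with probability tending to one.
\end{prop}
\begin{proof}
Put $\mu=2/a-1$. We claim that for each $\gamma\in(0,1)$ the rows contain an $(L,\sigma)$-noise with
\begin{equation}\label{eq:level}
N\sigma^2=N^{-\mu\gamma+o(1)},\qquad N\sigma^2/L^2=N^{\gamma+o(1)}.
\end{equation}
We call it the noise of level $\gamma$. Indeed, let $t=N^{(1-\gamma)/a}$. For some $\epsilon_N\to0$ we have $\P(|\xi|>tN^{\epsilon_N})\le\frac12\P(|\xi|>t)$. So some set $I_1=\{t'<|u|\le2t'\}$ with $t'=tN^{o(1)}$ has probability $N^{\gamma-1+o(1)}$. Lemma \ref{lem:bern}, with a fixed bounded set $I_2$ of positive probability, gives \eqref{eq:level}.

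Set
\[
C_0=\mu+5,\qquad C_1=\mu(C_0+1)+1,\qquad C_2=C_1+5,\qquad C_3=C_0+C_1+C_2,
\]
and let $\epsilon>0$ be small in terms of $a$. We have $\P(|x_1|>N^\epsilon)\le N^{1-p/a-p\epsilon}\E|\xi|^p\to0$ for $p<a$ close to $a$. Take $R=\Lambda=N^\epsilon$ and consider the grid of scales $w=4^{-k}\in[N^{-2},1]$. We work on the event that the conclusion of Lemma \ref{lem:typ} holds at every grid point, and that the conclusion of Lemma \ref{lem:ball} holds in the polynomially many applications below. It has probability $1-O(\ell^3N^{-\epsilon})$.

Write $\nu=N\sqrt w$. We claim that at every grid point with $\nu\ge N^{C_2\epsilon}$,
\begin{equation}\label{eq:boot}
\max_{i,j}Q^{(i)}_{jj}\le N^{C_0\epsilon}\frac nN,\qquad n\le\frac12N^{C_1\epsilon}\nu .
\end{equation}
We argue by induction on $k$. We may assume $n\le N^{C_1\epsilon}\nu$. This is trivial at $w=1$, and otherwise it follows from \eqref{eq:boot} at $4w$.

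By \eqref{eq:lower}, $n\gtrsim N^{-2\epsilon}\nu$, and so $w\le\nu/N\lesssim N^{2\epsilon}n/N$. Hence \eqref{eq:typ} gives $N/4$ indices $l$ with
\[
w\Gamma_{ll}\ge r:=N^{1-4\epsilon}\frac wn,\qquad\text{and}\qquad Nr=N^{-4\epsilon}\frac{\nu^2}n\ge N^\epsilon .
\]
By \eqref{eq:traces}, deleting row $i$ lowers the remaining numbers $w\Gamma_{ll}$ by at most $1$ in total. So the matrix $M$ of \eqref{eq:col} has at least $N/5$ diagonal entries in $[r/2,1]$. This range meets $O(\ell)$ dyadic intervals, and one of them contains at least $cN/\ell$ of these entries. Let $J$ be the set of all $l$ with $M_{ll}$ in that interval. Then
\[
m=\sum_{l\in J}M_{ll}\gtrsim\frac{Nr}\ell,\qquad\max_{l\in J}M_{ll}\lesssim\frac{\ell m}N .
\]
There are $O(\ell)$ candidates for $J$, each determined by $M$. So Lemma \ref{lem:ball} applies to the column $c$ with the noise of level $\epsilon$. It gives
\[
Q^{(i)}_{jj}\le\frac{8w}{\sigma^2m}\le N^{(4+\mu)\epsilon+o(1)}\frac nN,
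\]
which is the first bound in \eqref{eq:boot}. This bound allows us to apply Lemma \ref{lem:ball} to row $i$, with $M=Q^{(i)}$ and the noise of level $(C_0+1)\epsilon$. We get $w\Gamma_{ii}\le8w/(\sigma^2n)$. Summing over $i$ gives $n^2\le8\nu^2/(N\sigma^2)$, and the second bound follows from \eqref{eq:level}.

At the last grid point covered by \eqref{eq:boot} we have $n\le N^{(C_1+C_2)\epsilon}$. Using the monotonicity of $Q^{(i)}$, the bound $n(4w)\le4n(w)$ and $n^{(i)}\ge1$, we deduce that
\[
\max_jQ^{(i)}_{jj}(w)\le N^{C_3\epsilon-1}n^{(i)}(w)\qquad\text{for all }i\text{ and all }w\le1 .
\]
So the second bound in \eqref{eq:ass} holds for the noise of level $(C_3+1)\epsilon$. Let $w_0$ be the grid point in $[N^{-1/2},4N^{-1/2})$. By \eqref{eq:lower}, $n(w_0)\ge N^{3/4-3\epsilon}$. Then $\sigma^2n(w_0)/(\lambda w_0)\ge N^{1/4-O(\epsilon)}$, which gives the first bound in \eqref{eq:ass}.
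\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

\emph{Tightness.} Let $q_j=(1+\rho^2s_j^2)^{-1}$ for $j\le N$ and $q_j=0$ for $j>N$. Fix $K\ge K_0$ and use \eqref{eq:local} with $\epsilon=1/2$ at $\rho\sqrt w=4K$. It gives $n(w)\le8K$. So at most $16K$ singular values are below $\sqrt w$, and
\[
\sum_{j>16K}q_j\le\frac{2n(w)}{\rho^2w}\le\frac1K
\]
with probability $1-O(K^{-1}+\ell^{-1})$. Hence $(q_j)$ is tight in the space of summable sequences.

Pass to a subsequence along which it converges in law, and write the limit as $(1/(1+x_j))_j$ with $x_j\in[0,\infty]$. The traces $t_m(w/\rho^2)$ converge jointly, locally uniformly in $w>0$, to
\[
\bar t_m(w)=\sum_j\Big(\frac{w}{x_j+w}\Big)^m .
\]
By \eqref{eq:local}, $\bar t_1(w)/\sqrt w\to1$ almost surely as $w\to\infty$. In particular all the $x_j$ are finite. The Tauberian theorem for Stieltjes transforms \cite[Theorem 1.7.4]{BGT} turns $\sum_j(x_j+w)^{-1}\sim w^{-1/2}$ into $\#\{j:x_j\le x\}\sim\frac2\pi\sqrt x$. Thus $x_j/j^2\to\pi^2/4$ almost surely.

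\emph{The limit solves the loop equations.} Fix $p\ge2$, $F\in C_c^\infty(\R^r)$ and $\phi\in C_c^\infty(1/2,2)$. Let $\Psi(w)$ be $\cL_pF$ evaluated at the traces $t_m(w)$. It is bounded by a constant. Apply Proposition \ref{prop:loop}, with $\kappa\lesssim1$, to
\[
f=F(t_1(w),\dots,t_r(w))\,\phi\big(n(\lambda w)/\ell^3\big).
\]
By \eqref{eq:eta}, the last term of \eqref{eq:Lp} is $O(\ell^{-3})$. Integrating over $U$, we get
\begin{equation}\label{eq:integrated}
\E\int_U\phi\big(n(\lambda w)/\ell^3\big)\Psi(w)\,du\longrightarrow0 .
\end{equation}

The integrand vanishes outside $S=\{u\in U:\ell^3/2\le n(\lambda e^u)\le2\ell^3\}$. Suppose that $n(w_0)\ge\ell^4$. Then $S+\log\lambda\subset U$, and $\zeta_K=1$ on this set for $K=\ell^3/4$. Where $\theta\le1/2$, the function $\log n$ grows at rate at least $1/4$. Therefore
\[
|S|\le4\log4+2\int_U|\theta|\zeta_K\,du .
\]
Always $|S|\le3\ell$, so \eqref{eq:var-theta} gives $\E(|S|-4\log4)_+\to0$. Events of vanishing probability may therefore be ignored in \eqref{eq:integrated}.

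Use \eqref{eq:local} with $K=\ell^2$ and $\epsilon=\ell^{-1/2}$. With probability tending to one,
\[
n(\lambda w)/\ell^3=(1+o(1))\rho\sqrt w\qquad\text{uniformly for }\rho\sqrt w\in[1/4,4].
\]
This range of scales lies in $U$, and it contains $S$ by monotonicity. Changing variables and passing to the limit in \eqref{eq:integrated}, we find
\[
\int_0^\infty\phi(\sqrt w)\,\E\bar\Psi(w)\,\frac{dw}w=0,
\]
where $\bar\Psi(w)$ is $\cL_pF$ evaluated at the $\bar t_m(w)$. Since $\phi$ is arbitrary and $\E\bar\Psi$ is continuous, $\E\bar\Psi(1)=0$.

By Theorem \ref{thm:unique}, $(\rho s_j)_j$ converges along the full sequence, and the limit is the same for all matrices satisfying Assumption \ref{ass}.

\emph{Identification of the limit.} By Lemma \ref{lem:bern}, the rows of $G_N$ contain a noise with $L,\sigma$ independent of $N$. Proposition \ref{prop:dense} applies with $\tau=N^{1/4}\ell^{100}$. So $G_N$ satisfies Assumption \ref{ass}, with $w_0=o(N)$ and $\E n(w_0)/\sqrt N\to\infty$. Gaussian integration by parts, together with \eqref{eq:div} for $p=1$ and $f=1$, gives at scale $w_0$
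\[
w_0\,\E(N-n)=\E(n^2-t_1+t_2).
\]
By \eqref{eq:var}, the right side is $(1+o(1))(\E n)^2$. It follows first that $\E n=o(N)$, and then that $\E n\sim\sqrt{Nw_0}$. Using \eqref{eq:var} again, $\rho/\sqrt N\to1$ in probability. The common limit is therefore $(\mathfrak s_j)$.\qed

\subsection{Proof of Theorems \ref{thm:iid} and \ref{thm:rows}}\label{sub:final}

\begin{proof}[Proof of Theorem \ref{thm:rows}]
Apply Proposition \ref{prop:dense} with $\tau=\ell^{100}$, and then Theorem \ref{thm:crit}. Under the stronger hypothesis take $\tau=N^{1/4}\ell^{100}$. Then $\E n(w_0)/\sqrt N\to\infty$, and the scale is deterministic by \eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Since $\xi$ is not constant, Lemma \ref{lem:bern} provides a noise with $L,\sigma$ independent of $N$. For every $R>0$,
\[
\P(|x_1|>R)\le N\,\E\min(1,\xi^2/R^2)=\frac N{R^2}\int_0^R2t\,\P(|\xi|>t)\,dt .
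\]
Under the tail condition of the first part, this is $O(1/\ell)$ for $R=\sigma N\ell^{-100}$. If $\E|\xi|^p<\infty$ with $4/3<p\le2$, it is $O(NR^{-p})=o(1)$ for $R=\sigma N^{3/4}\ell^{-100}$. So the first part follows from Theorem \ref{thm:rows}.

For $a\ge2$ the second part is contained in the first. For $a<2$ it follows from Proposition \ref{prop:tail}, Theorem \ref{thm:crit} and \eqref{eq:var}, since Definition \ref{def:univ} is unaffected by a deterministic rescaling of the matrix.
\end{proof}

\section{Failure of universality below the first moment}\label{sec:sharp}

We choose the law so that, along a sequence of dimensions, exactly one row contains no large entry with positive probability. This row produces an isolated small singular value. Two lemmas are needed to keep the other singular values large.

\subsection{Two bounds for the inverse}

The first lemma is a simpler relative of Lemma \ref{lem:pos}, based on Welch's inequality \cite{We}.

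\begin{lem}\label{lem:dust}
If $S$ is an $N\times N$ matrix with i.i.d.\ rows and $N\ge3$, then
\[
\P\big(S\text{ is invertible and }\|S^{-1}\|_{\HS}>10\|S^{-1}\|\big)\le\frac56 .
\]
\end{lem}
\begin{proof}
The event is an open set of matrices. Adding a Gaussian matrix with variance tending to zero, we may thus assume that the rows have a density. Let $\Gamma=(SS^T)^{-1}$, the Gram matrix of the columns of $S^{-1}$, and put
\[
\pi_i=\frac{\Gamma_{ii}}{\tr\Gamma},\qquad\gamma_{ij}=\frac{\Gamma_{ij}^2}{\Gamma_{ii}\Gamma_{jj}},\qquad a_i=\sum_j\pi_j(1-\gamma_{ij}),\qquad z_{ij}=\frac{\pi_i\pi_j(1-\gamma_{ij})^2}{a_ia_j}.
\]
Deleting row $i$ turns $\Gamma_{jj}$ into $\Gamma_{jj}(1-\gamma_{ij})$. So $\pi_j(1-\gamma_{ij})/a_i=\Gamma^{(i)}_{jj}/\tr\Gamma^{(i)}$.

Given the rows other than $i\ne j$, we therefore have $z_{ij}=g(x_i)g(x_j)$ for a function $0\le g\le1$. Also $\gamma_{ij}=\langle u_i,u_j\rangle^2$, where $u_i$ is the normalized projection of $x_i$ on the plane orthogonal to those rows. The $2\times2$ matrix $Y=\E[g(x_i)u_iu_i^T]$ satisfies $\tr Y^2\ge(\tr Y)^2/2$. Hence
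\[
\E Z\ge0,\qquad\text{where}\quad Z=\sum_{i,j}z_{ij}\Big(\gamma_{ij}-\frac12\Big).
\]

The sine of the angle between two lines satisfies the triangle inequality. Averaging over a third index gives $1-\gamma_{ij}\le2(a_i+a_j)$. It follows that $\sum z_{ij}\le4$, and so $Z\le2$ always. On the event in the statement,
\[
1-a_i=\frac{(\Gamma^2)_{ii}}{\Gamma_{ii}\tr\Gamma}\le\frac1{100}\qquad\text{for all }i .
\]
There $\sum z_{ij}\ge0.98$ and $\sum z_{ij}\gamma_{ij}\le0.02$, so $Z\le-0.47$. The probability of the event is thus at most $2/2.47<5/6$.
\end{proof}

The second lemma uses the orthogonality of minors, as in \cite{BCG}.

\begin{lem}\label{lem:pert}
Let $X$ be a deterministic $(N-1)\times N$ matrix with a right inverse $Y$ such that $\|Y\|_{\HS}^2\le T$. Let $E$ have i.i.d.\ centered entries of variance $v$, where $0<vT\le1/100$. With probability at least $3/4$, the matrix $X+E$ has a right inverse of norm at most $10\sqrt T$.
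\end{lem}
\begin{proof}
By the Cauchy--Binet formula,
\[
\Delta(E):=\det(I+EY)=\sum_{|J|=|J'|}\det E_{JJ'}\det Y_{J'J}.
\]
The minors of $E$ are orthogonal, and those of order $k$ have second moment $k!\,v^k$. The squares of the minors of order $k$ of $Y$ add up to at most $T^k/k!$. So the part of degree $k$ of the multilinear polynomial $\Delta$ has second moment at most $(vT)^k$. It follows that
\[
\E(\Delta-1)^2\le\frac1{99},\qquad\E\|\nabla\Delta\|_{\HS}^2\le\sum_{k\ge1}\frac kv(vT)^k\le2T .
\]
With probability at least $3/4$ we thus have $\Delta\ge1/2$ and $\|\nabla\Delta\|_{\HS}\le5\sqrt T$. The matrix $Y(I+EY)^{-1}=(\nabla\Delta)^T/\Delta$ is the required right inverse.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

We use the following result of Basak and Rudelson \cite[Theorem 1.1]{BR}. Let $S$ be an $N\times N$ matrix with i.i.d.\ Bernoulli$(p)$ entries, where $p\le1/2$ and $Np\ge\log(1/p)$. There are absolute constants $c,C>0$ such that, for all $\epsilon>0$,
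\begin{equation}\label{eq:BR}
\P\Big(s_1(S)\le c\epsilon\exp\Big(-C\frac{\log(1/p)}{\log(Np)}\Big)\sqrt{\frac pN},\ S\text{ has no zero row or column}\Big)\le\epsilon+N^{-c}.
\end{equation}

Choose $N_k$ inductively, with $N_{k}\ge N_{k-1}^4$ and $N_k$ sufficiently large in terms of $k$ and $N_1,\dots,N_{k-1}$. Put
\[
p_k=\frac{\log N_k+4}{N_k},\qquad M_k=N_k^{1+1/k},\qquad p_k'=N_k^{-3},\qquad M_k'=\frac{M_kp_k}{p_k'}.
\]
Let $\delta_k,\delta_k'$ be independent Bernoulli variables with parameters $p_k,p_k'$, and define
\[
\xi=\sum_{k\ge1}(M_k\delta_k-M_k'\delta_k').
\]
Each summand is centered, and almost surely only finitely many are nonzero. For $0<p<1$,
\[
\E|\xi|^p\le\sum_k\Big(M_k^pp_k+(M_kp_k)^pN_k^{-3(1-p)}\Big)<\infty .
\]

Let $N=N_k$ with $k\ge2$. With probability tending to one, all the variables $\delta_j'$ with $j\ge k$ and $\delta_j$ with $j>k$ vanish in all $N^2$ entries. So it suffices to consider
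\[
D=M_kS+E .
\]
Here $S$ has i.i.d.\ Bernoulli$(p_k)$ entries. The matrix $E$ is independent of $S$ and has i.i.d.\ centered entries, whose variance $v_k$ depends only on $N_1,\dots,N_{k-1}$.

The matrix $S$ has a zero row or column with probability at most $2e^{-4}$. By \eqref{eq:BR} with $\epsilon=0.01$, we have $s_1(S)\ge N^{-1-1/(2k)}$ with probability at least $0.95$. By Lemma \ref{lem:dust}, with probability at least $0.1$,
\[
\|(M_kS)^{-1}\|_{\HS}^2\le T:=100N^{-1/k}.
\]
In that case $M_kS^{(i)}$ has a right inverse $Y$ with $\|Y\|_{\HS}^2\le T$, obtained by deleting column $i$ of $(M_kS)^{-1}$.

Let $\mathcal A_i$ be the event that $M_kS^{(i)}$ has such a right inverse and that row $i$ of $S$ is zero. These events are disjoint. By independence of the rows,
\[
\P\Big(\bigcup_i\mathcal A_i\Big)\ge0.1\,N(1-p_k)^N\ge10^{-3}.
\]

Condition on $S\in\mathcal A_i$. Since $D^TD\succeq(D^{(i)})^TD^{(i)}$, Lemma \ref{lem:pert} shows that with probability at least $3/4$,
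\[
s_2(D)\ge\frac1{10\sqrt T}=\frac{N^{1/(2k)}}{100}.
\]
Let $u$ be a unit vector in the kernel of $D^{(i)}$, chosen as a function of $D^{(i)}$. Row $i$ of $D$ is row $i$ of $E$, which is independent of $u$. So $\E|Du|^2=v_k$, and $s_1(D)\le2\sqrt{v_k}$ with probability at least $3/4$. Both bounds hold with probability at least $1/2$. They imply $s_2(D)>ks_1(D)$, because $N_k$ is large in terms of $k$ and $v_k$. This proves the inequality in the theorem. Its last assertion follows because $\mathfrak s_1>0$ almost surely.\qed

\end{document}
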